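\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{example}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Mk}{\widetilde{\cm}^0_k}

\title[Monopoles with arbitrary symmetry breaking]{Harmonic forms and S-duality for $SU(N)$ monopoles with arbitrary symmetry breaking}
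\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
S-duality predicts the $L^2$ harmonic forms on centred moduli spaces of magnetic monopoles. When the unbroken gauge group is non-abelian, some constituent monopoles are massless, and the forms known in the abelian case stop being square integrable. We treat $SU(N)$ with arbitrary symmetry breaking, using the hyperk\"ahler metrics defined by Nahm's equations. We show that there are no $L^2$ harmonic forms unless the magnetic charge is $k$ times a root. In that case they form the same representation of $\Z_k$ as those on the strongly centred moduli space of $SU(2)$ monopoles of charge $k$. Hence every bound state predicted by S-duality exists, including the one sought by Lee, Weinberg and Yi in 1996, and the exact count for all $N$ and all patterns of symmetry breaking is equivalent to Sen's conjecture for $SU(2)$.
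\end{abstract}

\maketitle

\section{Introduction}

In 1994, Sen observed that the S-duality of supersymmetric Yang--Mills theory makes exact predictions about $L^2$ harmonic forms on the moduli spaces $\Mk$ of strongly centred $SU(2)$ monopoles \cite{Sen}. His conjecture has guided much of the later work on the Hodge theory of non-compact hyperk\"ahler manifolds. Segal and Selby proved that the predicted forms exist \cite{SS}, and Hitchin proved that there are no others when $k=2$ \cite{Hit}. Further cases have been deduced from an announced compactification of $\Mk$ \cite{FKS, KR}.

For the gauge group $SU(N)$ there is a centred moduli space
\[
\cm^0(\lambda,m)
\]
for each list $\lambda$ of eigenvalues of the Higgs field at infinity and each admissible magnetic charge $m$. We define it by Nahm's equations in Section~\ref{sec.nahm}. The symmetry breaking is called maximal if the eigenvalues are distinct. In that case, when $m$ is a root, the harmonic form required by duality was found by Gauntlett and Lowe \cite{GL} and Lee, Weinberg and Yi \cite{LWY1} for $N=3$, and by Gibbons \cite{Gib} for all $N$.

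When eigenvalues coincide, the unbroken group is non-abelian and some of the constituent monopoles become massless. Lee, Weinberg and Yi pointed out that duality still requires a harmonic form \cite[\S 6]{LWY2}. The first case is the breaking of $SU(N)$ to $U(1)\times SU(N-2)\times U(1)$, where the moduli space carries the Taubian--Calabi metric. The limit of Gibbons's form is not square integrable there, and the missing form was recorded as an open problem in \cite{Yi, Lee}. The method of Segal and Selby cannot supply it, since the manifold is contractible. Hu has recently compared the two sides of the duality using stratified moduli spaces \cite{Hu}, but the limiting forms used there are not shown to be square integrable.

Our main result, Theorem~\ref{thm.main}, covers all $\lambda$ and $m$. It says that $\cm^0(\lambda,m)$ has no $L^2$ harmonic forms unless $m$ is $k$ times a root, and that in this case its $L^2$ harmonic forms and those of $\Mk$ are isomorphic as representations of $\Z_k$. Together with \cite{SS}, this proves that all the forms predicted by S-duality exist. The exact count is reduced to Sen's conjecture for $SU(2)$, which we do not prove. It is therefore unconditional except when $m$ is $k$ times a root with $k\geq 3$.

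The argument does not require a description of the metric at infinity. It has two parts. The first is general. We show that a hyperk\"ahler manifold with a potential satisfying one gradient bound obeys a Hardy inequality on forms of odd degree. This is a quaternionic version of the estimates of Donnelly and Fefferman \cite{DF} and Gromov \cite{Gro}; for related uses of the hyperk\"ahler structure see \cite{Hit, Ver}. The inequality holds with a uniform constant under Witten's deformation \cite{Wit} by a triholomorphic circle action, and under the Taub--NUT deformation of the metric. These two deformations give upper and lower bounds for the space of harmonic forms in terms of the fixed locus, which need not be compact. In the second part we construct such a potential on $\cm^0(\lambda,m)$, and find a circle action whose fixed locus is either empty or $\Mk$.

Section~\ref{sec.prelim} fixes notation and defines the moduli spaces. The Hardy inequality is proved in Section~\ref{sec.hardy}, and the two bounds in Section~\ref{sec.local}. Section~\ref{sec.estimates} contains the estimates for Nahm's equations. In Section~\ref{sec.main} we prove Theorem~\ref{thm.main}, work out some examples, and comment on other gauge groups.

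\section{Preliminaries}\label{sec.prelim}

\subsection{Harmonic forms}\label{sec.harmonic}
Differential forms have complex coefficients and need not be homogeneous. Let $M$ be a complete oriented Riemannian manifold, and let $\ch(M)$ be its space of $L^2$ harmonic forms. These forms are closed and coclosed, and there is an orthogonal decomposition
\[
L^2=\ch(M)\oplus\overline{dC_c^\infty}\oplus\overline{d^*C_c^\infty}.
\]
We call the three components of a form its harmonic, exact and coexact parts. The first two summands make up the closed $L^2$ forms. Thus $\ch(M)$ is a quotient of that space, and is unchanged up to canonical isomorphism if the metric is replaced by a uniformly equivalent one. By Stokes' theorem,
\begin{equation}\label{e.stokes}
\int_M\xi\wedge\xi'=0\quad\text{if $\xi\in\overline{dC_c^\infty}$ and $\xi'$ is closed and in $L^2$.}
\end{equation}
If a finite abelian group $\Gamma$ acts by isometries, then $\ch(M)_\chi$ denotes the isotypic component for a character $\chi$ of $\Gamma$.

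Suppose $M$ is connected, and let $r$ be the distance from a point. We use smooth compactly supported functions $0\le\beta_R\le 1$ with $\beta_R=1$ on $\{r\le R\}$ and $|d\beta_R|\le C/(1+r)$, where $C$ is independent of $R\ge1$. They can be chosen invariant under a given compact group of isometries.

\subsection{Potentials}\label{sec.potential}
Let $(M,g)$ be hyperk\"ahler, with complex structures $I_1,I_2,I_3=I_1I_2$, and put $I_0=1$. For an endomorphism $B$ of $TM$, write
\[
B^{\HH}=\frac14\sum_{a=0}^3I_a^{-1}BI_a.
\]
If $B$ commutes with the complex structures, then
\begin{equation}\label{e.average}
(I_bB)^{\HH}=0\qquad(b=1,2,3).
\end{equation}
We view Hessians as endomorphisms. A smooth function $\Phi\ge1$ is a \textbf{$\kappa$-potential} if
\[
(\Hess\Phi)^{\HH}=1\qquad\text{and}\qquad|d\Phi|^2\le\kappa\Phi.
\]
For instance, on $\HH$ the function $1+\frac12|x|^2$ is a $2$-potential, and $1+\frac23|\operatorname{Im}x|^2$ is an $\frac83$-potential. A $\kappa$-potential restricts to a $\kappa$-potential on any totally geodesic hyperk\"ahler submanifold. Since $\Phi^{1/2}$ is Lipschitz, we have
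\begin{equation}\label{e.cutoff}
\big\|\Phi^{1/2}|d\beta_R|\,\alpha\big\|\to0\quad\text{as $R\to\infty$, for every $\alpha\in L^2$.}
\end{equation}

\subsection{The Taub--NUT deformation}\label{sec.TN}
Let $K$ generate a triholomorphic circle action by isometries, so that $\nabla K$ is skew and commutes with the $I_a$. A moment map is a function $\mu:M\to\R^3$ with $\nabla\mu_a=I_aK$. For $c>0$, the \textbf{Taub--NUT deformation} of $g$ (cf.~\cite{GRG}) is
\[
g_c=g+c\sum_{a=1}^3d\mu_a^2-\frac cW(K^\flat)^2,\qquad W=1+c|K|^2.
\]
It multiplies $g$ by $W^{-1}$ on $\R K$ and by $W$ on the span of $I_1K,I_2K,I_3K$, and agrees with $g$ on the orthogonal complement. Its volume form is $W$ times that of $g$.

\begin{Lem}\label{lem.TN}
The metric $g_c$ is hyperk\"ahler. If $\Phi$ is an invariant $\kappa$-potential for $g$ and $\kappa\ge\frac83$, then $\Phi_c=\Phi+\frac23c|\mu|^2$ is a $\kappa$-potential for $g_c$.
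\end{Lem}

\begin{proof}
Let $\R$ act on $M\times\HH$ with generator $\widehat K=K+c^{-1/2}\partial/\partial x_0$. The zero set of the moment map is $\{\operatorname{Im}x=-\sqrt c\,\mu\}$, and the slice $x_0=0$ identifies the hyperk\"ahler quotient \cite{HKLR} with $M$. Projecting orthogonally to $\widehat K$ shows that the quotient metric is $g_c$.

The function $\Phi+\frac23|\operatorname{Im}x|^2$ is an invariant $\kappa$-potential on the product, and it descends to $\Phi_c$. Its gradient can only become shorter on the quotient. On horizontal vectors, the two Hessians differ by a component of the second fundamental form of the zero set. This is a linear combination of the Hessians $I_a\nabla\widehat K$ of the moment map, so it does not contribute to $(\Hess\Phi_c)^\HH$, by \eqref{e.average}.
\end{proof}

\subsection{Nahm data}\label{sec.nahm}
We recall the description of $SU(N)$ monopoles by Nahm data. See \cite{HM, Bi98} for maximal symmetry breaking, \cite{Dan} for $SU(3)$, and \cite{CN} for the general case.

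Fix real numbers $\lambda_1\le\dots\le\lambda_N$, and let $\Sigma$ be the set of their values. Put $L=\lambda_N-\lambda_1$. Let $m\in\Z^N$ be nonzero, with $\sum m_j=0$. For $s\notin\Sigma$ and $\sigma\in\Sigma$, set
\[
k(s)=\sum_{\lambda_j<s}m_j,\qquad r_\sigma=k(\sigma-)-\sum_{\lambda_j=\sigma,\ m_j<0}|m_j|.
\]
The charge $m$ is \textbf{admissible} if every $r_\sigma$ is nonnegative. On the two sides of $\sigma$ we then write
\[
\C^{k(\sigma\pm)}=\C^{r_\sigma}\oplus\bigoplus_{\lambda_j=\sigma,\ \pm m_j>0}\C^{|m_j|}.
\]
We call the first summand the continuing block and the others the pole blocks. On each side, fix skew-Hermitian matrices $\rho_1,\rho_2,\rho_3$ with $[\rho_1,\rho_2]=\rho_3$ cyclically, which vanish on the continuing block and act irreducibly on each pole block. We use the Hilbert--Schmidt norm on matrices, and put $|\rho|^2=\sum|\rho_a|^2$.

Let $\bi_1,\bi_2,\bi_3$ be the quaternion units. A \textbf{Nahm datum} $(T,Q)$ consists of a function $T=T_0+\sum\bi_aT_a$, with $T_a(s)\in\fu(k(s))$ smooth for $s\notin\Sigma$, and a vector $Q_j\in\HH\otimes_\C\C^{r_{\lambda_j}}$ for each $j$ with $m_j=0$. We require that $T_0$ and $T_a-\rho_a/(s-\sigma)$ be bounded near $\sigma$ on each side, and that
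\begin{equation}\label{e.nahm}
\nabla_sT_1+[T_2,T_3]=0\quad\text{cyclically, where }\nabla_s=\tfrac d{ds}+[T_0,\cdot\,].
\end{equation}
We also require that the jump at $\sigma$ of the continuing block of $(T_1,T_2,T_3)$ cancel the sum of the $U(r_\sigma)$ moment maps of the $Q_j$ with $\lambda_j=\sigma$.

A gauge transformation is a function $G(s)\in U(k(s))$, smooth and Lipschitz on each interval, whose two limits at $\sigma$ are the identity on the pole blocks and a common element $G_\sigma$ on the continuing block. It acts on $Q_j$ through $G_{\lambda_j}$. We denote the set of gauge classes by $\cm(\lambda,m)$. It is a smooth hyperk\"ahler manifold, with metric $\int|\dot T|^2ds+|\dot Q|^2$ and with $I_a$ given by left multiplication by $\bi_a$. Indeed, cutting each interval in half presents it as the hyperk\"ahler quotient, by a free action of a product of unitary groups, of a product of quaternionic vector spaces and Bielawski's spaces of solutions with one pole \cite{Bi97}.

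We will use the standard description of the tangent space. Let $\fg$ be the $H^1$ completion of the gauge Lie algebra. An element $u$ acts by the vector field
\[
u^\#=\Big(-\nabla_su+\sum\bi_a[u,T_a],\ (u_{\lambda_j}Q_j)_j\Big).
\]
The four subspaces $I_a\fg^\#$ of $L^2$ are mutually orthogonal, and the tangent space is the orthogonal complement of their sum. Its elements are called horizontal. We write $u\cdot v$ for the derivative of $u^\#$ in the direction $v$. It is $\HH$-linear in $v$, and $\|u\cdot v\|\le2\sup_s|u|_{\mathrm{op}}\|v\|$.

Adding constant scalar matrices to $T$ gives four parallel vector fields. The \textbf{centred moduli space} $\cm^0(\lambda,m)$ consists of the data with $\int\tr T\,ds=0$, modulo the gauge transformations with $\int\tr(G'G^{-1})\,ds=0$. The Riemannian product $\HH\times\cm^0(\lambda,m)$ covers $\cm(\lambda,m)$.

\begin{Rem}
For $N=2$, Nakajima proved that this metric is the $L^2$ metric on the space of monopoles \cite{Nak}. Thus $\cm^0(\lambda,(k,-k))$ is, up to scale, the connected manifold $\Mk$ of \cite{AH}. The same isometry is expected for all $N$. Our results concern the Nahm metric and do not use it.
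\end{Rem}

\subsection{The prediction of S-duality}\label{sec.prediction}
Let $\epsilon_1,\dots,\epsilon_N$ be the standard basis of $\Z^N$. An admissible charge with exactly two nonzero entries is a multiple of a root,
\[
m=k(\epsilon_j-\epsilon_l),\qquad k\ge1,\quad\lambda_j<\lambda_l.
\]
In this case the centre $\Z_k$ of $SU(k)$ acts on $\cm^0(\lambda,m)$, through the functions $G(s)\in SU(k)$ for which $G(\lambda_j)=1$ and $G(\lambda_l)$ is central. Its characters record the electric charge modulo $k$.

The gauge theory has one multiplet of massive vector bosons for each pair of distinct eigenvalues. S-duality carries it to states whose magnetic and electric charges are coprime multiples of the corresponding root. The prediction is therefore
\begin{equation}\label{e.prediction}
\ch(\cm^0(\lambda,m))\cong
\begin{cases}
\bigoplus_{\chi\text{ of order }k}\C_\chi&\text{if $m$ is $k$ times a root,}\\
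0&\text{if $m$ is not a multiple of a root.}
\end{cases}
\end{equation}
\textbf{Sen's conjecture} is the case $N=2$.

\section{A Hardy inequality for forms of odd degree}\label{sec.hardy}

In this section $M$ is a complete connected hyperk\"ahler manifold with a $\kappa$-potential $\Phi$, where $\kappa<4$. We put
\[
C_\kappa=\frac{2\sqrt\kappa}{4-\kappa}.
\]
We first prove an inequality for general Dirac operators, and then apply it to differential forms in Proposition~\ref{prop.hardy}.

Consider a Hermitian bundle of Clifford modules, with Clifford multiplication $\gamma$ satisfying $\gamma(v)^*=-\gamma(v)$ and $\gamma(v)^2=-|v|^2$. Give it a unitary Clifford connection. In terms of an orthonormal frame $e_j$, define
\[
D=\sum_j\gamma(e_j)\nabla_j,\qquad\nu=\frac i4\sum_j\gamma(e_j)\gamma(I_1e_j).
\]
The operator $\nu$ is parallel and Hermitian. A quaternionic line $\HH e$, with $|e|=1$, contributes
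\begin{equation}\label{e.line}
\tfrac i2\big(\gamma(e)\gamma(I_1e)+\gamma(I_2e)\gamma(I_3e)\big)
\end{equation}
to the sum. This has eigenvalues in $\{0,\pm1\}$, and the contributions of orthogonal lines commute. Hence the eigenvalues of $\nu$ are integers.

\begin{Lem}\label{lem.dirac}
Suppose that the curvature $\Omega$ of the connection satisfies $\Omega(Jv,Jv')=\Omega(v,v')$ for every unit quaternion $J$.
\begin{enumerate}
\item The operator $\nu$ commutes with $D^2$.
\item If $\eta$ is a smooth compactly supported section with $\nu\eta=n\eta$ and $n\ne0$, then $\|\Phi^{-1/2}\eta\|\le C_\kappa\|D\eta\|$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $D_J=\sum\gamma(Je_j)\nabla_j$. The Lichnerowicz formula reads
\[
D_J^2=\nabla^*\nabla+\tfrac12\sum_{j,l}\gamma(Je_j)\gamma(Je_l)\Omega(e_j,e_l),
\]
so $D_J^2=D^2$ by hypothesis. Since $[\nu,\gamma(v)]=i\gamma(I_1v)$, we have $e^{-ix\nu}De^{ix\nu}=D_J$ for $J=e^{xI_1}$. This proves (1).

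For (2), let $Y=\nabla\log\Phi$, and consider
\[
B=\sum_{a=0}^3\re\int_M\big\langle D_{I_a}\eta,\ i\gamma(I_1I_aY)\eta\big\rangle.
\]
As $\|D_{I_a}\eta\|=\|D\eta\|$ and $|Y|^2\le\kappa/\Phi$, we have
\begin{equation}\label{e.Bupper}
|B|\le4\sqrt\kappa\,\|D\eta\|\,\|\Phi^{-1/2}\eta\|.
\end{equation}
On the other hand, $B=-\sum_j\re\int\langle\nabla_j\eta,P_j\eta\rangle$, where
\[
P_j=\sum_{a=0}^3i\gamma(I_ae_j)\gamma(I_1I_aY).
\]
By \eqref{e.average}, $\sum_a\langle I_ae_j,I_1I_aY\rangle=0$, so $P_j$ is Hermitian. Integration by parts now gives $B=\frac12\int\langle\eta,(\sum_j\nabla_jP_j)\eta\rangle$. Replacing $e_j$ by $I_a^{-1}e_j$ in the $a$-th term, we find
\[
\sum_j\nabla_jP_j=4i\sum_j\gamma(e_j)\,\gamma\big(I_1(\nabla Y)^\HH e_j\big).
\]
Let $\Pi$ be the orthogonal projection onto $\HH\nabla\Phi$. Then
\[
(\nabla Y)^\HH=\frac1\Phi\Big(1-\frac{|d\Phi|^2}{4\Phi}\Pi\Big).
\]
Write $\nu_\Pi$ for the contribution \eqref{e.line} of this line, which we take to be zero where $d\Phi=0$. We obtain
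\[
B=8\int_M\frac1\Phi\Big\langle\eta,\Big(\nu-\frac{|d\Phi|^2}{4\Phi}\nu_\Pi\Big)\eta\Big\rangle.
\]
Since $|n|\ge1$ and $\nu_\Pi$ has norm at most $1$, it follows that $|B|\ge(8-2\kappa)\|\Phi^{-1/2}\eta\|^2$. Comparison with \eqref{e.Bupper} proves (2).
\end{proof}

Now let $K$ generate a triholomorphic circle action by isometries, possibly the trivial one. For $t\in\R$, put
\[
d_t=d+it\,\iota_K,\qquad D_t=d_t+d_t^*.
\]
On invariant forms we have $d_t^2=0$.

\begin{Prop}\label{prop.hardy}
For every $t\in\R$ and every smooth, compactly supported, invariant form $\eta$ of odd degree,
\[
\|\Phi^{-1/2}\eta\|\le C_\kappa\|D_t\eta\|.
\]
\end{Prop}

\begin{proof}
The bundle of forms has two anticommuting Clifford multiplications,
\[
\gamma(v)=v^\flat\wedge{}-\iota_v,\qquad\gamma'(v)=i(v^\flat\wedge{}+\iota_v).
\]
The operator $D_t$ is the Dirac operator of $\gamma$ and the connection $\nabla-itK^\flat$. Similarly, $D_t'=i(d_t-d_t^*)$ is the Dirac operator of $\gamma'$ and $\nabla+itK^\flat$. Both connections satisfy the hypothesis of Lemma~\ref{lem.dirac}, because the Riemann curvature and $dK^\flat$ do.

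Let $\nu$ and $\nu'$ be the corresponding operators. They commute with each other and with the circle action, and they preserve the parity of the degree. On invariant forms $D_t^2=D_t'^2$, and this operator commutes with both $\nu$ and $\nu'$. We may therefore assume that $\nu\eta=n\eta$ and $\nu'\eta=n'\eta$.

Expanding the definitions gives
\[
\nu+\nu'=i\sum_j(I_1e_j)^\flat\wedge\iota_{e_j}.
\]
Up to sign, the right side acts by $p-q$ on forms of type $(p,q)$ for $I_1$. Hence $n+n'$ is odd, and one of $n,n'$ is nonzero. The result follows from Lemma~\ref{lem.dirac}, since $\|D_t\eta\|=\|D_t'\eta\|$.
\end{proof}

Let $\ck_t$ be the space of invariant $L^2$ forms of even degree in the kernel of $D_t$. Since $M$ is complete, $D_t$ is essentially self-adjoint on $C_c^\infty$ \cite{Che}. The identity $\|D_t\psi\|^2=\|d_t\psi\|^2+\|d_t^*\psi\|^2$ for invariant forms then shows that $\ck_t$ is annihilated by $d_t$ and $d_t^*$.

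\begin{Cor}\label{cor.hardy}
Let $\zeta$ be a smooth compactly supported form of even degree.
\begin{enumerate}
\item If $\zeta$ is invariant, then $\dist_{L^2}(\zeta,\ck_t)\le C_\kappa\|\Phi^{1/2}D_t\zeta\|$.
\item The coexact part of $\zeta$ has norm at most $C_\kappa\|\Phi^{1/2}d\zeta\|$.
\end{enumerate}
Moreover, every element of $\ch(M)$ has even degree.
\end{Cor}

\begin{proof}
The component $\zeta^\perp$ of $\zeta$ orthogonal to $\ck_t$ is a limit of forms $D_t\eta$, with $\eta$ as in Proposition~\ref{prop.hardy}. For such $\eta$,
\[
|\langle\zeta^\perp,D_t\eta\rangle|=|\langle D_t\zeta,\eta\rangle|\le C_\kappa\|\Phi^{1/2}D_t\zeta\|\,\|D_t\eta\|.
\]
This proves (1). For the other statements, take the trivial action. The coexact part $\zeta^{co}$ is a limit of forms $D_0\eta$ and satisfies $\langle\zeta^{co},D_0\eta\rangle=\langle d\zeta,\eta\rangle$, so (2) follows in the same way. If $\alpha\in\ch(M)$ is odd, apply the proposition to $\beta_R\alpha$ and let $R\to\infty$.
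\end{proof}

\section{Localizing harmonic forms to the fixed locus}\label{sec.local}

We keep the assumptions of Section~\ref{sec.hardy}, and increase $\kappa$ if necessary so that $\frac83\le\kappa<4$. Let $\Gamma$ be a finite abelian group, and suppose that $S^1\times\Gamma$ acts by triholomorphic isometries preserving $\Phi$. Let $K\neq0$ generate the circle, and assume that its fixed locus $F$ is connected or empty. Then $F$ is a complete, totally geodesic hyperk\"ahler submanifold. We write $\pi:V\to F$ for its normal bundle and $A$ for the endomorphism $\nabla K$ of $V$. The weights of the circle on $V$ are nonzero integers, so $|Av|\ge|v|$. The main results of this section are Propositions~\ref{prop.upper} and~\ref{prop.lower}.

\subsection{The upper bound}\label{sec.upper}
In this subsection we assume that the curvature of $M$ and $\nabla K$ are bounded, and that for some $c_0>0$,
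\begin{equation}\label{e.uniform}
|K|\ge c_0\min\{1,\dist(\cdot,F)\}.
\end{equation}
If $F$ is empty, this means that $|K|\ge c_0$.

\begin{Lem}\label{lem.tube}
For small $\delta>0$, the normal exponential map is a diffeomorphism from an open subset of $\{v\in V:|v|<2\delta\}$ onto $U=\{|K|<\delta\}$. Moreover, for $\psi\in\ck_t$, the function $x\mapsto\sup_{B(x,1)}|\psi|^2$ is integrable on $F$.
\end{Lem}

\begin{proof}
Use the normal connection and parallel transport along normal geodesics. The field $K$ is a Jacobi field along these geodesics, $\nabla^2K$ is a contraction of the curvature with $K$, and $F$ is totally geodesic. Hence, uniformly over $F$,
\begin{equation}\label{e.jacobi}
d\exp=1+O(|v|^2),\qquad K=Av+O(|v|^3),\qquad\nabla K=A+O(|v|^2),
\end{equation}
where $A$ is extended by zero on $TF$. Choose $\varepsilon<1$ so that, for $|v|\le\varepsilon$, the map $d\exp$ has a uniformly bounded inverse and $|K|$ increases at rate at least $\frac12$ along rays. Take $\delta<\min\{c_0\varepsilon,\varepsilon/4\}$.

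The set $U'=\{|v|<\varepsilon\}\cap\exp^{-1}U$ is star-shaped in each fibre and lies in $\{|v|<2\delta\}$. By \eqref{e.uniform}, it maps onto $U$. Paths in $U$ lift to $U'$, since $F$ is complete and $d\exp$ has a bounded inverse. Thus $U'\to U$ is a covering. Each component of $U$ meets $F$, and a point of $F$ has only one preimage. This proves the first statement.

The Lichnerowicz formula for $D_t$ gives $\Delta|\psi|^2\ge-C|\psi|^2$, where $\Delta=\tr\Hess$. Therefore $e^{\sqrt Cy}|\psi|^2$ is subharmonic on the Ricci-flat manifold $M\times\R_y$, and the mean value inequality \cite{LS} gives
\[
\sup_{B(x,1)}|\psi|^2\le\frac{C}{\vol B(x,2)}\int_{B(x,2)}|\psi|^2.
\]
If $x'\in B(x,2)$, then volume doubling gives $\vol B(x,2)\ge C^{-1}\vol B(x',3)$. Since $F$ has an embedded tube of uniform radius, $\vol B(x',3)\ge C^{-1}\vol_F(F\cap B(x',2))$. The second statement now follows from Fubini's theorem.
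\end{proof}

The next lemma adapts the usual proof of the localization formula \cite[Ch.~7]{BGV}. Since $K$ vanishes on $F$, a $d_t$-closed form restricts to a closed form on $F$.

\begin{Lem}\label{lem.inject}
Let $t\ne0$. The map $\ck_t\to\ch(F)$ taking $\psi$ to the harmonic part of $\psi|_F$ is injective.
\end{Lem}

\begin{proof}
For $\psi$ of even degree, the equation $d_t^*\psi=0$ is equivalent to $d_t(*\bar\psi)=0$. Thus $\Psi=\psi\wedge*\bar\psi$ is an integrable $d_t$-closed form, and $\int_M\Psi=\|\psi\|^2$. Put $\theta=K^\flat$, and for $s\ge0$ let
\[
\Xi_s=\exp\big(\tfrac{is}t\,d_t\theta\big)=e^{-s|K|^2}\exp\big(\tfrac{is}t\,d\theta\big).
\]
We have $\partial_s\Xi_s=\frac it\,d_t(\theta\wedge\Xi_s)$. For $s>0$, both this form and $\theta\wedge\Xi_s$ are bounded. Stokes' theorem with the cutoffs $\beta_R$ shows that $\int_M\Psi\wedge\Xi_s$ is constant, so it equals $\|\psi\|^2$.

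Let $s\to\infty$. The integral over $M\setminus U$ tends to zero, since $d\theta$ is bounded. On $U$, pull back by $v\mapsto\exp(v/\sqrt s)$. Then $\Psi$ converges to $\pi^*(\Psi|_F)$, and $s\theta$ converges smoothly on compact sets to an invariant $1$-form $\theta_0$ on $V$. By \eqref{e.jacobi}, the pullback of $s\,d\theta$ is bounded by $C(1+|v|^2)$, and the pullback of $s|K|^2$ is at least $|v|^2/4$. Lemma~\ref{lem.tube} allows us to use dominated convergence, and we obtain
\[
\|\psi\|^2=\int_F\psi|_F\wedge(*\bar\psi)|_F\wedge\pi_*\exp\big(\tfrac it\,d_t\theta_0\big).
\]
The first two factors are closed and in $L^2$. The third is bounded, and it is closed because it is the fibre integral of a rapidly decreasing $d_t$-closed form. If $\psi|_F$ has no harmonic part, then the right side vanishes by \eqref{e.stokes}.
\end{proof}

\begin{Prop}\label{prop.upper}
Suppose that the curvature and $\nabla K$ are bounded, and that \eqref{e.uniform} holds. Then $\dim\ch(M)_\chi\le\dim\ch(F)_\chi$ for every character $\chi$ of $\Gamma$. In particular, $\ch(M)=0$ if $F$ is empty.
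\end{Prop}

\begin{proof}
As in \cite{Hit}, the circle acts trivially on $\ch(M)$. Indeed, if $\alpha\in\ch(M)$ has weight $w$, then $iw\alpha=d\iota_K\alpha$. Pairing with $\beta_R\alpha$ and using $|K|\le C(1+r)$ gives $w\|\alpha\|^2=0$ in the limit.

Let $\ch'\subset\ch(M)_\chi$ be finite dimensional. For $\alpha\in\ch'$, the form $\beta_R\alpha$ is invariant and even, and
\[
|D_t(\beta_R\alpha)|\le\big(|d\beta_R|+|t|\beta_R|K|\big)|\alpha|.
\]
Using \eqref{e.cutoff}, choose first $R$ large and then $t\ne0$ small, so that
\[
C_\kappa\|\Phi^{1/2}D_t(\beta_R\alpha)\|<\|\beta_R\alpha\|\qquad\text{for all }0\ne\alpha\in\ch'.
\]
By Corollary~\ref{cor.hardy}(1), projecting $\beta_R\alpha$ to $\ck_t$ gives an injection $\ch'\to(\ck_t)_\chi$. The map of Lemma~\ref{lem.inject} is $\Gamma$-equivariant, so the result follows.
\end{proof}

\subsection{The lower bound}\label{sec.lower}
We now drop the assumptions of Section~\ref{sec.upper}. We assume instead that $F$ is nonempty, that $A^2=-1$, and that there is a moment map $\mu$, normalized to vanish on $F$. Our aim is to extend forms from $F$ to $M$ with uniform control in the metrics $g_c$ as $c\to\infty$.

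Let $4p$ be the rank of $V$. The symmetric involution $I_1A$ splits $V$ into eigenbundles $V_+\oplus V_-$, which are exchanged by $I_2$. We orient these bundles by $I_1$. The quadratic part of $\mu_a$ along $F$ is $q_a(v)=\frac12\langle I_aAv,v\rangle$. For $v=v_++v_-$, this gives
\[
q_1=\tfrac12(|v_+|^2-|v_-|^2),\qquad q_2=\langle I_3v_+,v_-\rangle,\qquad q_3=-\langle I_2v_+,v_-\rangle.
\]
Put $z=(q_2,q_3)/q_1\in\R^2$. On the cone $|v_-|<\frac12|v_+|$, let $v_-^\perp$ be the component of $v_-$ orthogonal to $I_2v_+$ and $I_3v_+$. The circle orbit of $(v_+,v_-^\perp)/|v_+|$ is a point $y_+(v)$ of an oriented vector bundle of rank $2p-2$ over the complex projective bundle of $V_+$. Exchanging the signs defines $y_-$. The maps $z$ and $y_\pm$ are invariant under the circle and under dilations.

\begin{Lem}\label{lem.thom}
There are closed $\Gamma$-invariant $2p$-forms $\varphi_\pm$ on $V$ with the following properties.
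\begin{enumerate}
\item On $\{|v|\ge3\}$, the form $\varphi_\pm$ is supported in the cone $|v_\mp|\le\frac18|v_\pm|$ and equals $z^*\tau_\pm\wedge y_\pm^*\omega_\pm$ there. Here $\tau_\pm$ is a compactly supported $2$-form on $\R^2$, and $\omega_\pm$ is a Thom form.
\item The supports of $\varphi_+$ and $\varphi_-$ meet only in $\{|v|\le1\}$, and $\pi_*(\varphi_+\wedge\varphi_-)=1$.
\item The restrictions to the fibres of $V$ of $\varphi_\pm$ on $\{|v|\le3\}$, and of $y_\pm^*\omega_\pm$ along $\{|v|=3\}$ in the cone of \textup{(1)}, are bounded uniformly over $F$.
\end{enumerate}
\end{Lem}

\begin{proof}
Choose $\tau_+$ and $\omega_+$ with small support and suitable sign. The pair $(z,y_+)$ gives coordinates transverse to $V_+\setminus0$, so $z^*\tau_+\wedge y_+^*\omega_+$ is a Thom form for the projection $V\to V_+$ over $V_+\setminus0$.

Let $\vartheta_+$ be the pullback to $V$ of a Thom form of $V_-$ supported in $|v_-|\le\frac18$. Over $\{|v_+|>\frac12\}$, the Thom isomorphism gives
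\[
z^*\tau_+\wedge y_+^*\omega_+-\vartheta_+=d\eta,
\]
where $\eta$ has compact vertical support in the open disc bundle $|v_-|<\frac12|v_+|$. Let $b$ be a smooth function that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$, and put $\varphi_+=\vartheta_++d(b(|v_+|)\eta)$. Define $\varphi_-$ symmetrically. Then (1) holds. The two supports meet only where $|v_+|,|v_-|\le\frac18$, and $\varphi_+\wedge\varphi_-=\vartheta_+\wedge\vartheta_-$. This gives (2).

The bundle $V$, with the endomorphisms $I_a$ and $A$, is determined by the Hermitian bundle $V_+$. The latter is pulled back from the tautological bundle on a compact Grassmannian. To obtain (3), make all the choices over that Grassmannian and pull them back. Finally, average over $\Gamma$. This preserves the three properties, because $z$ is $\Gamma$-invariant and an average of Thom forms is a Thom form.
\end{proof}

Fix $h\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Let $\varphi_{\pm,c}$ be the pullback of $\varphi_\pm$ by $v\mapsto\sqrt c\,v$. For a smooth compactly supported form $\xi$ on $F$, put
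\[
\Theta_c^\pm\xi=h(\sqrt c\,q_1)\,\varphi_{\pm,c}\wedge\pi^*\xi.
\]
For large $c$ this form is supported in $|v|\le2c^{-1/4}$, and we transfer it to $M$ by the exponential map. We write $|\cdot|_c$ and $\|\cdot\|_c$ for the norms defined by $g_c$.

\begin{Lem}\label{lem.extend}
There is a constant $C_0$, independent of $\xi$, such that
\[
\limsup_{c\to\infty}\|\Theta_c^\pm\xi\|_c\le C_0\|\xi\|,\qquad
\limsup_{c\to\infty}\|\Phi_c^{1/2}d\Theta_c^\pm\xi\|_c\le C_0\|\Phi^{1/2}d\xi\|.
\]
\end{Lem}

\begin{proof}
Write $\varrho=|v|$. In this proof the constants $C$ do not depend on $\xi$, and the estimates hold over the support of $\xi$ once $c$ is large enough.

For any form $\eta$ we have $|\eta|_c^2\le W|\eta|^2$. If $\iota_K\eta=0$, then $|\eta|_c\le|\eta|$. Also $|d\mu_a|_c=|K|/\sqrt W\le c^{-1/2}$. The function $\mu_a$ is even in $v$, since $-1\in S^1$ acts by $v\mapsto-v$. Therefore $d(\mu_a-q_a)$ is $O(\varrho^3)=o(c^{-1/2})$, and it annihilates $K$. It follows that
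\begin{equation}\label{e.dq}
|dq_a|_c\le2c^{-1/2}.
\end{equation}

In the region $\varrho\le3c^{-1/2}$ we have $W\le C$. By Lemma~\ref{lem.thom}(3), $|\varphi_{\pm,c}|\le Cc^p$ there, because components with a factor along $F$ are of lower order in $c$. The fibres of this region have volume at most $Cc^{-2p}$. Its contribution to $\|\Theta_c^\pm\xi\|_c^2$ is thus at most $C\|\xi\|^2$.

In the region $\varrho\ge3c^{-1/2}$ we have $W\le Cc\varrho^2$, and $|q_1|\ge\varrho^2/4$ on the support. By \eqref{e.dq} and dilation invariance,
\[
|z^*\tau_\pm|_c\le Cc^{-1}\varrho^{-4},\qquad|y_\pm^*\omega_\pm|_c\le C\varrho^{2-2p}.
\]
The contribution of this region is at most
\begin{equation}\label{e.radial}
C\|\xi\|^2\int c^{-2}\varrho^{-8}\,\varrho^{4-4p}\,c\varrho^2\,\varrho^{4p-1}\,d\varrho
=C\|\xi\|^2\int\frac{d\varrho}{c\varrho^3}\le C\|\xi\|^2.
\end{equation}
This proves the first estimate.

For the second, observe that $\Phi_c\le C\pi^*\Phi$ on the support, because $c|\mu|^2\le Cc\varrho^4\le C$ and $\Phi\ge1$. The form $d\Theta_c^\pm\xi$ is the sum of $\Theta_c^\pm d\xi$ and a term containing the differential of $h(\sqrt c\,q_1)$. The first summand is estimated as above. By \eqref{e.dq}, that differential is bounded in the norm $|\cdot|_c$, and it is supported where $\varrho\ge C^{-1}c^{-1/4}$. Over this range the integral in \eqref{e.radial} is $O(c^{-1/2})$, so the second summand tends to zero.
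\end{proof}

\begin{Prop}\label{prop.lower}
Suppose that $F$ is nonempty, that $A^2=-1$, and that $K$ is bounded and has a moment map. Then $\dim\ch(M)_\chi\ge\dim\ch(F)_\chi$ for every character $\chi$ of $\Gamma$.
\end{Prop}

\begin{proof}
Since $K$ is bounded, each $g_c$ is uniformly equivalent to $g$. It is therefore complete, and it suffices to find harmonic forms for one metric $g_c$. By Lemma~\ref{lem.TN}, Corollary~\ref{cor.hardy} holds for $g_c$ with the same constant $C_\kappa$.

Let $\ch'\subset\ch(F)_\chi$ be finite dimensional. Its elements are even, by Corollary~\ref{cor.hardy} applied to $F$. For $\alpha\in\ch'$ of norm $1$, put
\[
\zeta_+=\Theta_c^+(\beta_R\alpha),\qquad\zeta_-=\Theta_c^-(\beta_R{*\bar\alpha}),
\]
using the cutoffs and Hodge star of $F$. These forms are even. For large $c$, Lemma~\ref{lem.thom}(2) gives
\begin{equation}\label{e.pairing}
\int_M\zeta_+\wedge\zeta_-=\|\beta_R\alpha\|^2.
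\end{equation}

Suppose that $\zeta_+$ has no harmonic part for $g_c$. By \eqref{e.stokes}, its exact part pairs only with the coexact part of $\zeta_-$. Corollary~\ref{cor.hardy}(2) then bounds \eqref{e.pairing} by
\[
C_\kappa\Big(\|\Phi_c^{1/2}d\zeta_+\|_c\|\zeta_-\|_c+\|\zeta_+\|_c\|\Phi_c^{1/2}d\zeta_-\|_c\Big).
\]
By Lemma~\ref{lem.extend}, the upper limit of this expression as $c\to\infty$ is at most
\[
2C_\kappa C_0^2\,\big\|\Phi^{1/2}|d\beta_R|\,\alpha\big\|.
\]
As $R\to\infty$, this tends to $0$ by \eqref{e.cutoff}, while \eqref{e.pairing} tends to $1$. The estimates are uniform on the unit sphere of $\ch'$. Hence, if we choose first $R$ and then $c$ large, taking the harmonic part of $\zeta_+$ embeds $\ch'$ in $\ch(M,g_c)_\chi$.
\end{proof}

\section{Potentials and circle actions on $\cm^0(\lambda,m)$}\label{sec.estimates}

We now check that the results of Section~\ref{sec.local} apply to the moduli spaces. The main point is Proposition~\ref{prop.potential}, which gives a potential with $\kappa=\frac{10}3$ for all choices of poles. Throughout, $m$ is admissible. For a Nahm datum, put
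\[
E(s)=\sum_{a=1}^3|T_a(s)|^2.
\]

\begin{Lem}\label{lem.E}
\begin{enumerate}
\item $E'=-6\langle T_1,[T_2,T_3]\rangle$ and $E''=6\sum_a|\nabla_sT_a|^2$.
\item Near an end $\sigma$ of an interval,
\[
E=\frac{|\rho|^2}{(s-\sigma)^2}+O(1),\qquad E'=-\frac{2|\rho|^2}{(s-\sigma)^3}+O\big(|s-\sigma|^{-1}\big).
\]
\item On that interval, $(s-\sigma)^2E$ is a nondecreasing function of $|s-\sigma|$. In particular, $E\ge|\rho|^2/(s-\sigma)^2$.
\end{enumerate}
\end{Lem}

\begin{proof}
Statement (1) follows from \eqref{e.nahm}. For the others we may take $\sigma=0$ and $s>0$, and use a gauge on the interval with $T_0=0$. Write $T_a=\rho_a/s+t_a$, with $t_a$ bounded, and put $b=\sum\langle\rho_a,t_a\rangle$. Equation \eqref{e.nahm} gives $b'=-2b/s+O(1)$. Thus $(s^2b)'=O(s^2)$ and $b=O(s)$. Expanding $E$ and the cubic expression for $E'$ proves (2).

If $E$ vanishes at a point, then it vanishes on the whole interval. Otherwise, (1) and the Cauchy--Schwarz inequality give $3(E')^2\le2EE''$. This says that $E^{-1/2}$ is concave. It is also positive, so $E^{-1/2}/s$ is nonincreasing, which proves (3).
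\end{proof}

The arguments in the next lemma follow Kronheimer \cite{Kro} and Bielawski \cite{Bi97, Bi10}. For $u\in\fg$, the function $|u|$ is continuous across $\Sigma$ and vanishes at $\lambda_1$. Hence
\begin{equation}\label{e.sup}
\sup_s|u|^2\le L\int|\nabla_su|^2ds\le L\|u^\#\|^2.
\end{equation}

\begin{Lem}\label{lem.complete}
The manifold $\cm^0(\lambda,m)$ is complete and has bounded curvature.
\end{Lem}

\begin{proof}
It suffices to consider $\cm(\lambda,m)$. Let $v,v'$ be horizontal vector fields. Differentiating the equation $\langle v',I_au^\#\rangle=0$ and using \eqref{e.sup}, we find
\[
|\langle\partial_vv',I_au^\#\rangle|=|\langle v',I_a(u\cdot v)\rangle|\le2\sqrt L\,\|u^\#\|\,\|v\|\,\|v'\|.
\]
For $a=1,2,3$, this bounds the second fundamental form of the space of solutions. For $a=0$, it bounds the O'Neill tensor of the quotient map. The formulas of Gauss and O'Neill then bound the curvature.

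Now take a bounded sequence in $\cm(\lambda,m)$. Lifting paths horizontally, we can represent it by data at bounded $L^2$ distance from a fixed datum. Consider a half-interval with end $\sigma=0$, and pass to the gauge $T_0=0$ by a transformation equal to $1$ at $0$. These transformations are bounded in $H^1$. By the one-dimensional Hardy inequality, $T_a-\rho_a/s$ remains bounded in $L^2$.

Lemma~\ref{lem.E}(3) now shows that $B=(sT_1,sT_2,sT_3)$ is uniformly bounded on the half-interval. It solves an autonomous equation in the variable $x=\log s$, and $\int|B-\rho|^2e^{-x}dx$ is bounded. Therefore $B$ is uniformly close to the equilibrium $\rho$ for all $s$ below some fixed $s_0$. Since $B-\rho=O(e^x)$, the values $B(s_0)$ lie in a compact part of the local unstable manifold of $\rho$. These values, the vector $Q$, and the unitary values of the gauge transformations at the midpoints determine a point of $\cm(\lambda,m)$ continuously. Thus a subsequence converges.
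\end{proof}

By Lemma~\ref{lem.E}(2), we can define a gauge invariant function
\[
S=\lim_{\varepsilon\to0}\Big(\int_{\dist(s,\Sigma)>\varepsilon}E\,ds-\frac1\varepsilon\sum|\rho|^2\Big)+\frac34|Q|^2,
\]
where the sum runs over all ends of all intervals.

\begin{Prop}\label{prop.potential}
For a sufficiently large constant $C$, the function $\Phi=\frac23(S+C)$ is a $\frac{10}3$-potential on $\cm^0(\lambda,m)$.
\end{Prop}

\begin{proof}
Again we may work on $\cm(\lambda,m)$. A unit quaternion $q$ acts by $(T,Q)\mapsto(qTq^{-1},qQ)$, followed by a unitary transformation that restores the residues. This is an isometry, and it rotates the complex structures as left multiplication by $q$ does. Let $X_a$ be the Killing field corresponding to $\frac12\bi_a$. Then $\nabla X_a-\frac12I_a$ commutes with the complex structures. By \eqref{e.average}, the vector field $Z=-\sum_aI_aX_a$ satisfies
\begin{equation}\label{e.HessS}
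(\nabla Z)^\HH=\tfrac32.
\end{equation}

We next choose a convenient representative of $Z$. On each interval, fix a smooth function $f$ which equals $s-\sigma$ near each end $\sigma$ and satisfies $(1-f')^2\le2$. This is possible because the only other constraint is that $f'$ have mean zero. By \eqref{e.nahm}, the function $fT_a$ is Lipschitz, and its boundary values are $\rho_a$. We may therefore use it to restore the residues. With this choice, $X_1$ is the horizontal projection of
\[
\Big(-\nabla_s(fT_1)-\bi_2(T_3+f\nabla_sT_3)+\bi_3(T_2+f\nabla_sT_2),\ \tfrac12\bi_1Q\Big),
\]
and similarly for $X_2$ and $X_3$. The horizontal projection is $\HH$-linear, so $Z$ is the projection of
\[
\widehat Z=\Big(\sum_a\bi_a\widehat Z_a,\ \tfrac32Q\Big),\qquad\widehat Z_a=(f'+2)T_a+3f\nabla_sT_a.
\]

We claim that $Z=\nabla S$. By the cubic formula in Lemma~\ref{lem.E}(1), the derivative of $E+\frac12(fE)'$ along a path of solutions is $\sum_a\langle\widehat Z_a,\dot T_a\rangle$. By Lemma~\ref{lem.E}(2), the integral of $(fE)'$ over $\{\dist(s,\Sigma)>\varepsilon\}$ is independent of the solution, up to $O(\varepsilon)$. Integrating along the path and letting $\varepsilon\to0$ proves the claim. With \eqref{e.HessS}, this gives $(\Hess\Phi)^\HH=1$.

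It remains to bound $Z$. Lemma~\ref{lem.E}(1) gives
\begin{align*}
\sum_a|\widehat Z_a|^2&=(f'+2)^2E+3f(f'+2)E'+\tfrac32f^2E''\\
&=\big(3+(1-f')^2\big)E+\big(6fE+\tfrac32f^2E'\big)'.
\end{align*}
By Lemma~\ref{lem.E}(2), the last term integrates over $\{\dist(s,\Sigma)>\varepsilon\}$ to $-\frac3\varepsilon\sum|\rho|^2+O(\varepsilon)$. Hence
\[
|dS|^2\le\|\widehat Z\|^2=3S+\int(1-f')^2E\,ds.
\]
Choose $\delta>0$ so that $f'=1$ within distance $\delta$ of $\Sigma$. By Lemma~\ref{lem.E}(3),
\[
\int_{\dist(s,\Sigma)>\delta}E\,ds\le S+\frac1\delta\sum|\rho|^2.
\]
For large $C$ we therefore have $\Phi\ge1$ and $|dS|^2\le5(S+C)$. The last inequality says that $|d\Phi|^2\le\frac{10}3\Phi$.
\end{proof}

We turn to circle actions. Choose an integer $w_j$ for each $j$ with $m_j\ne0$, subject to $\sum m_jw_j=0$. Let $\fg_w$ be the affine space defined like $\fg$, except that $u$ has boundary value $iw_j$ on the $j$-th pole block. The smooth elements of $\fg_w$ generate one and the same triholomorphic circle action on $\cm^0(\lambda,m)$, and this action preserves $S$. Its generator $K_w$ is the horizontal projection of $u^\#$. Thus
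\begin{equation}\label{e.min}
|K_w|=\min_{u\in\fg_w}\|u^\#\|,
\end{equation}
and $u^\#$ is horizontal for the unique minimizer $u$.

\begin{Lem}\label{lem.circle}
\begin{enumerate}
\item The endomorphism $\nabla K_w$ is bounded.
\item If the $w_j$ are distinct, then $|K_w|$ has a positive lower bound.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $u$ be the minimizer at a given point, and put $w_0=\max|w_j|$. Truncate the eigenvalues of $-iu$ to the interval $[-w_0,w_0]$. This preserves $\fg_w$. A function with Lipschitz constant $1$ does not increase Hilbert--Schmidt norms of derivatives or commutators, and truncation does not increase $|u_{\lambda_j}Q_j|$. By uniqueness, $u$ is unchanged, so $|u|_{\mathrm{op}}\le w_0$. Since $u^\#$ is horizontal at the given point, $\nabla_vK_w$ is the horizontal projection of $u\cdot v$. Its norm is at most $2w_0\|v\|$.

(2) Choose $\phi\in C_c^\infty(\R)$ with $\sum m_j\phi(w_j)=1$. For $u\in\fg_w$, the contributions of the continuing blocks cancel in the identity
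\[
\int\frac d{ds}\tr\phi(-iu)\,ds=-\sum m_j\phi(w_j)=-1.
\]
The integrand is bounded by a fixed multiple of $|\nabla_su|$. Hence $\|u^\#\|$ is bounded below.
\end{proof}

\section{Harmonic forms and the S-duality spectrum}\label{sec.main}

We can now compare $\ch(\cm^0(\lambda,m))$ with the prediction \eqref{e.prediction}. No assumption is made on the multiplicities of the eigenvalues.

\begin{Thm}\label{thm.main}
Let $\lambda_1\le\dots\le\lambda_N$, and let $m$ be an admissible charge.
\begin{enumerate}
\item If $m$ is not a multiple of a root, then $\ch(\cm^0(\lambda,m))=0$.
\item If $m=k(\epsilon_j-\epsilon_l)$ with $k\ge1$, then
\[
\ch(\cm^0(\lambda,m))\cong\ch(\Mk)
\]
as representations of $\Z_k$.
\end{enumerate}
\end{Thm}

\begin{proof}
By Lemma~\ref{lem.complete} and Proposition~\ref{prop.potential}, each component of $\cm^0(\lambda,m)$ is complete, has bounded curvature, and has a $\frac{10}3$-potential.

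(1) At least three entries of $m$ are nonzero. The hyperplane $\sum m_jw_j=0$ is then contained in none of the hyperplanes $w_j=w_l$, so it has an integer point with distinct coordinates. The result follows from Lemma~\ref{lem.circle} and Proposition~\ref{prop.upper}, with $F$ empty.

(2) The data have rank $k$ on $(\lambda_j,\lambda_l)$, with irreducible poles at the two ends. There is one vector in $\HH^k$ for each eigenvalue strictly between $\lambda_j$ and $\lambda_l$, counted with multiplicity. If there is no such eigenvalue, then $\cm^0(\lambda,m)$ is $\Mk$ up to scale, and we are done.

Otherwise, take $w_j=w_l=1$ and write $K=K_w$. The constant function $u=i$ lies in $\fg_w$, so the circle acts by $(T,Q)\mapsto(T,e^{ix}Q)$, through the centre of $U(k)$. It commutes with $\Z_k$, and it has the moment map $\mu_a=\frac12\langle I_a(iQ),Q\rangle$. Let $b$ be a smooth real function which equals $1$ at $\lambda_j$ and $\lambda_l$ and vanishes at the eigenvalues between them. Taking $u=ib$ in \eqref{e.min} gives $|K|^2\le k\int(b')^2ds$. Thus $K$ is bounded.

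Any element of $\fg_w$ is $u=i+u_1$ with $u_1\in\fg$. If $\sup|u_1|\ge\frac12$, then $\int|\nabla_su|^2ds\ge1/(4L)$ by \eqref{e.sup}. If not, then the $Q$-component of $u^\#$ has norm at least $\frac12|Q|$. Hence
\begin{equation}\label{e.KQ}
|K|\ge\tfrac12\min\{L^{-1/2},|Q|\}.
\end{equation}
The fixed locus is therefore $F=\{Q=0\}$. Here $T$ has no jumps, so $F$ is $\Mk$ up to scale, with its usual action of $\Z_k$. The normal directions are the variations of $Q$, and so $A^2=-1$.

We check \eqref{e.uniform}. The gradient of $\frac12|Q|^2$ is the horizontal projection of $(0,Q)$. This vector is orthogonal to $\fg^\#$ and to the four parallel fields. For $u\in\fg$ and $a=1,2,3$, inequality \eqref{e.sup} gives
\[
|\langle(0,Q),I_au^\#\rangle|\le\sqrt L\,\|u^\#\|\,|Q|^2.
\]
It follows that the gradient of $|Q|$ has length at least $\frac12$ wherever $0<|Q|\le1/(4\sqrt L)$. Following the negative gradient, and using completeness, we get $\dist(\cdot,F)\le2|Q|$ in this region. Together with \eqref{e.KQ}, this proves \eqref{e.uniform}.

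By Proposition~\ref{prop.upper}, a component that does not meet $F$ has no harmonic forms. On the component containing $F$, Propositions~\ref{prop.upper} and~\ref{prop.lower} both apply with $\Gamma=\Z_k$. They show that every character occurs with the same multiplicity on the two sides.
\end{proof}

\begin{Cor}\label{cor.main}
Let $m$ be $k$ times a root, with $\lambda$ arbitrary.
\begin{enumerate}
\item Every character of $\Z_k$ of order $k$ occurs in $\ch(\cm^0(\lambda,m))$.
\item The prediction \eqref{e.prediction} holds for $(\lambda,m)$ if and only if Sen's conjecture holds in charge $k$. In particular, it holds for $k\le2$.
\end{enumerate}
\end{Cor}

\begin{proof}
Segal and Selby show that, for $\chi$ of order $k$, the map
\[
H_c^{2k-2}(\Mk)_\chi\to H^{2k-2}(\Mk)_\chi
\]
is nonzero, and hence that $\ch(\Mk)_\chi\ne0$ \cite{SS}. The space $\widetilde{\cm}^0_1$ is a point, and Sen's conjecture for $k=2$ is proved in \cite{Hit}. Now apply Theorem~\ref{thm.main}.
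\end{proof}

\begin{example}\label{ex.LWY}
Let $\lambda_1<\lambda_2=\dots=\lambda_{N-1}<\lambda_N$ and $m=\epsilon_1-\epsilon_N$. The data have rank $1$, and $\cm^0(\lambda,m)$ is $\HH^{N-2}$ with the Taub--NUT deformation $g_c$ of the flat metric by the diagonal circle, where
\[
c=\frac{(\lambda_2-\lambda_1)(\lambda_N-\lambda_2)}{\lambda_N-\lambda_1}.
\]
This is the Taubian--Calabi metric of \cite{LWY2}. By Theorem~\ref{thm.main}, its space of $L^2$ harmonic forms is a line. The proof of Proposition~\ref{prop.lower} shows that this line lies in the middle degree. It is spanned by a real form, which must be self-dual up to sign and invariant under the unbroken group $SU(N-2)$. This is the bound state required in \cite[\S 6]{LWY2}.
\end{example}

\begin{example}
Let $N=4$ and $\lambda_1<\lambda_2=\lambda_3<\lambda_4$. It is customary to arrange that $m_2\le m_3$ and to record the partial sums of $m$ as $(k_1,[k_2],k_3)$, where $k_2$ counts the massless monopoles. Figure~\ref{fig1} lists some small charges. The charge $(2,[1],0)$ gives Dancer's eight-dimensional manifold \cite{Dan}.
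\end{example}

\begin{figure}[ht]
\begin{tabular}{|c|c||c|c|}
\hline
$(k_1,[k_2],k_3)$&$m$&$\dim\cm^0$&$\dim\ch(\cm^0)$\\
\hline\hline
$(1,[0],0)$&$(1,-1,0,0)$&$0$&$1$\\
$(1,[0],1)$&$(1,-1,1,-1)$&$4$&$0$\\
$(1,[1],1)$&$(1,0,0,-1)$&$8$&$1$\\
$(2,[0],0)$&$(2,-2,0,0)$&$4$&$1$\\
$(2,[1],0)$&$(2,-1,-1,0)$&$8$&$0$\\
$(2,[1],1)$&$(2,-1,0,-1)$&$12$&$0$\\
$(2,[2],2)$&$(2,0,0,-2)$&$20$&$1$\\
\hline
\end{tabular}
\caption{Harmonic forms for $SU(4)$ broken to $U(1)\times SU(2)\times U(1)$. For the charges $(2,[0],0)$ and $(2,[2],2)$, the group $\Z_2$ acts by its nontrivial character.}
\label{fig1}
\end{figure}

Sections~\ref{sec.hardy} and~\ref{sec.local} do not refer to a gauge group, so it is natural to ask about the other compact simple groups. The boundedness of $K$ cannot be dropped from Proposition~\ref{prop.lower}: flat $\HH$ has a circle action with one fixed point, and no $L^2$ harmonic forms. This space occurs as a centred moduli space for $SO(5)$ \cite{LWY2}. For $SU(N)$ we found a bounded field because every vector $Q_j$ sits at an eigenvalue strictly between the two poles. In other types a bounded field with the right fixed locus need not exist, and the lower bound will require a further argument.

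\end{document}
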